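\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\kvec{{\boldsymbol{k}}}
\def\ivec{{\boldsymbol{i}}}
\def\kmax{k_{\mathrm{max}}}
\def\Hrk{{\mathcal{H}_r(\kvec)}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\eps{\varepsilon}
\def\tO{\widetilde{O}}
\def\one{\mathbf{1}}
\def\Ex{\mathbb{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Asymptotic enumeration of uniform hypergraphs\\ with widely varying degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $r\geq 3$, and let $\kvec$ be a sequence of positive integers whose sum $M$ is a multiple of $r$. We prove an asymptotic formula for the number of simple $r$-uniform hypergraphs with degree sequence $\kvec$. The formula is $r$ times the Bethe approximation, divided by the square root of a determinant. Let $J$ be the sum of the $t$ largest degrees, where $t$ is least with $\binom{t}{r-1}\geq\kmax$. The formula holds whenever $J\leq(1-\eps)M/r$, and the constant $1/r$ is best possible. More generally, it holds if $J\leq(1-\eps)M$ and $\kvec$ remains fractionally realisable when each degree is changed by a proportion of at most $\eps$. This covers sparse and dense hypergraphs, power laws with any exponent greater than 2, and maximum degree linear in $M$.
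\end{abstract}

\section{Introduction}

Hypergraphs record relations which involve several objects at once, and in applications their degrees are often very uneven. A \emph{simple $r$-uniform hypergraph} on $[n]=\{1,\ldots,n\}$ is a set of $r$-subsets of $[n]$, called \emph{edges}. Our aim is to count such hypergraphs by degree sequence, for fixed $r\geq3$, without requiring the degrees to be small or comparable to each other.

We first set up the notation. Let $\kvec=(k_1,\ldots,k_n)$ be a sequence of integers with $\kmax=k_1\geq\cdots\geq k_n\geq1$, and let $M=\sum_ik_i$. Asymptotics are as $M\to\infty$ through multiples of $r$. Write $\Hrk$ for the set of simple $r$-uniform hypergraphs on $[n]$ with degree sequence $\kvec$. Define
\[
t=\min\Bigl\{s:\binom{s}{r-1}\geq\kmax\Bigr\},\qquad J=\sum_{i\leq \min(t,n)}k_i .
\]
A real vector is \emph{fractionally realisable} if the $r$-subsets of $[n]$ can be given weights in $[0,1]$ so that, for each $i$, the sets containing $i$ have total weight equal to its $i$th entry.

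A \emph{flag} is a pair $(i,e)$, where $e$ is an $r$-set and $i\in e$. Let $\mathrm{e}_j$ be the $j$th elementary symmetric function. The \emph{Bethe equations}, in positive unknowns indexed by flags, are
\begin{equation}\label{bethe}
y_{ie}=\prod_{j\in e\setminus i}x_{je},\qquad
x_{ie}=\frac{\mathrm{e}_{k_i-1}(y_{if}:f\ni i,\ f\neq e)}{\mathrm{e}_{k_i}(y_{if}:f\ni i,\ f\neq e)}.
\end{equation}
Eliminating $y$ expresses $x$ as a fixed point of a rational map. Given a solution, let $K$ be the Jacobian matrix of that map at $x$, and put
\[
\cB=\prod_i \mathrm{e}_{k_i}(y_{ie}:e\ni i)\ \prod_e\Bigl(1+\prod_{i\in e}x_{ie}\Bigr)^{1-r},\qquad \cD=\det(I-K).
\]

\begin{theorem}\label{main}
Fix an integer $r\geq3$ and $\eps\in(0,1)$. Suppose that $M\to\infty$ and that
\begin{itemize}
\item[\emph{(A)}] every real vector $\kvec'$ with $|k_i'-k_i|\leq\eps k_i$ for all $i$ is fractionally realisable, and
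\item[\emph{(B)}] $J\leq(1-\eps)M$.
\end{itemize}
Then, for any sufficiently large constant $C$, equations \eqref{bethe} have exactly one solution with $(\log M)^{-C}\leq x_{ie}M^{1-1/r}/k_i\leq(\log M)^C$ for all flags. This solution has $\cD>0$, and
\[
|\Hrk|=\frac{r\,\cB}{\sqrt{\cD}}\,\bigl(1+O(M^{-1/(40r)})\bigr).
\]
\end{theorem}

Condition (A) with $\eps=0$ is necessary for $\Hrk$ to be nonempty. The hypotheses are often easy to verify.

\begin{corollary}\label{explicit}
The conclusion of Theorem~\ref{main} holds in each of the following cases:
\begin{itemize}
\item[\emph{(a)}] $J\leq(1-\eps)M/r$;
\item[\emph{(b)}] $t\,\kmax\leq(1-\eps)M$;
\item[\emph{(c)}] condition \emph{(A)} holds and $k_n\geq\eps M/n$.
\end{itemize}
\end{corollary}

Case (a) allows one vertex to lie in all but a small fixed proportion of the edges. The constant $1/r$ cannot be increased: if all the other degrees equal 1 then $J=\kmax+o(M)$, and $\Hrk$ is empty when $\kmax>M/r$. Case (a) also includes all sequences with $\kmax=o(n^{r-1})$ and $k_i=O((M/n)(n/i)^{1/(\tau-1)})$ for a fixed $\tau>2$, since then $J=o(M)$. By (c), condition (A) alone is enough if the average degree is bounded, or if all degrees have the same order.

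When $J$ is small the determinant can be evaluated.

\begin{corollary}\label{constant}
If $J\leq M^{1-\eps}$ then $|\Hrk|\sim\sqrt r\,e^{(r-1)/2}\,\cB$.
\end{corollary}

We do not know whether a version of Theorem~\ref{main} holds under (A) alone in all cases. We have not tried to optimise the error term.

\subsection{History}

Regular hypergraphs were counted by Cooper, Frieze, Molloy and Reed~\cite{CFMR} for bounded degree, by Dudek, Frieze, Ruci\'nski and \v Sileikis~\cite{DFRS} for degree $o(n^{1/2})$, and by Kuperberg, Lovett and Peled~\cite{KLP} in a dense range. Our starting point is the following result of Blinovsky and Greenhill, which they extended to growing $r$ in~\cite{BG2}.

\begin{theorem}[{\cite[Theorem 1.1]{BG}}]
If $r\geq3$ is fixed, $\kmax\geq2$ and $\kmax^3=o(M)$, then
\[
|\Hrk|=\frac{M!}{(M/r)!\,(r!)^{M/r}\prod_ik_i!}\exp\biggl(-\frac{r-1}{2M}\sum_ik_i(k_i-1)+O(\kmax^3/M)\biggr).
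\]
\end{theorem}

This formula is more explicit than ours, and its error term is smaller when $\kmax$ is small. Kam\v cev, Liebenau and Wormald~\cite{KLW} reached $\kmax^2=o(M)$ for $r\geq4$. They also treated nearly regular sequences up to a small constant density. For the $k$-regular sequence, with $\lambda=k/\binom{n-1}{r-1}$, we have
\[
\cB=\binom{\binom{n-1}{r-1}}{k}^{\!n}\bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{(r-1)\binom nr},
\]
and Corollary~\ref{constant} agrees with their formula. Greenhill, Isaev, Makai and McKay~\cite{GIMM} gave a formula in terms of the maximum entropy equations. For fixed $r$ it requires all degrees to have the same order, and to be much larger than $n\log n$.

For graphs, dense irregular sequences were treated by Barvinok and Hartigan~\cite{BH}, and heavy-tailed sequences by Gao and Wormald~\cite{GW}. Our $J$ is the analogue of a parameter of Gao and Ohapkin~\cite{GO}. For $r\geq3$, even deciding whether $\Hrk$ is nonempty is NP-complete~\cite{DLMO}.

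Several ideas used below have earlier sources. Equations \eqref{bethe} are those of belief propagation, and $\cB$ is the Bethe approximation; see~\cite{YFW}. The determinant $\cD$ is the reciprocal of the zeta function studied by Watanabe and Fukumizu~\cite{WF}. Mori and Tanaka~\cite{MT} proposed the correction factor $\cD^{-1/2}$ for general partition functions, having derived it for large random covers of a fixed factor graph. The coordinates in Lemma~\ref{step} are those of the loop calculus of Chertkov and Chernyak~\cite{CC}. Revealing edges one at a time is the basis of the sequential methods of~\cite{BKS,KVV}, and doing so under the guidance of belief propagation is known as decimation~\cite{MRS}. The last step uses the switching method, as in~\cite{BG,DFRS}.

\subsection{The model, two preliminary lemmas and an outline of the proof}

A \emph{system} $S$ consists of positive degrees $k_i$, a family of $r$-sets (its \emph{edges}) with weights $w_e>0$, and an \emph{activity} $\mu\geq0$. A set $H$ of edges with degrees $d_i(H)\leq k_i$ has \emph{weight}
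\[
\prod_{e\in H}w_e\ \prod_i\frac{\mu^{k_i-d_i(H)}}{(k_i-d_i(H))!}.
\]
The missing units of degree are called \emph{monomers}. Let $Z(S)$ be the total weight of all $H$. If every $r$-set is an edge of weight 1 and $\mu=0$ then $Z(S)=|\Hrk|$. The system $S-e$ is obtained by deleting $e$. To obtain $S/e$ we also reduce the degree of each vertex of $e$ by 1, and discard any vertex of degree 0 together with its edges.

Let $c_{i,j}$ be the coefficient of $z^j$ in $\exp(\mu z)\prod_{f\ni i}(1+y_{if}z)$, and define $c^e_{i,j}$ in the same way with the factor for $e$ omitted. A \emph{solution} of $S$ is a positive solution of
\[
y_{ie}=w_e\prod_{j\in e\setminus i}x_{je},\qquad x_{ie}=c^e_{i,k_i-1}/c^e_{i,k_i}.
\]
Given a solution, define $\lambda_e$ by $\lambda_e/(1-\lambda_e)=w_e\prod_{i\in e}x_{ie}$, define $\cD$ as before, and put
\begin{gather*}
v_e=\lambda_e(1-\lambda_e),\qquad x_i=\frac{c_{i,k_i-1}}{c_{i,k_i}},\qquad X=\sum_ix_i,\qquad s_i^2=\mu x_i+\sum_{e\ni i}v_e,\\
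\cB=\prod_ic_{i,k_i}\prod_e(1-\lambda_e)^{r-1},\qquad F=\cB\,|\cD|^{-1/2}.
\end{gather*}
For a set $g$ of vertices, $x^g$ means $\prod_{i\in g}x_i$.

Vertex $i$ carries a random 0-1 vector $\sigma=(\sigma_{ie})_{e\ni i}$, with probabilities proportional to $\prod_ey_{ie}^{\sigma_{ie}}\cdot\mu^{k_i-|\sigma|}/(k_i-|\sigma|)!$. At a solution, $\Ex\sigma_{ie}=\lambda_e$. Hence $\cB$ is stationary with respect to each $x_{ie}$, and along a smooth family of solutions we have
\begin{equation}\label{envelope}
k_i=\mu x_i+\sum_{e\ni i}\lambda_e,\qquad \frac{\partial\log\cB}{\partial\log w_e}=\lambda_e,\qquad\frac{\partial\log\cB}{\partial\mu}=X.
\end{equation}

The next two lemmas concern one vertex, and we omit the index $i$. In their proofs we may assume that $\mu=0$, by replacing $\exp(\mu z)$ with $(1+\mu z/N)^N$ and letting $N\to\infty$. We may also add a \emph{ghost}, that is, an extra coordinate $f$ with $y_f\to0$. A ghost has $x_f=x$.

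\begin{lemma}\label{vertex}
\emph{(a)} Distinct coordinates of $\sigma$ have nonpositive covariance. Also $v_f\leq s^2/2$, and $\Ex\prod_{f\in A}\sigma_f\leq\prod_{f\in A}\lambda_f$ for every set $A$.

\emph{(b)} In the semidefinite order, the covariance matrix of $\sigma$ is at most $\diag(\lambda_f)$ and at most $2\diag(v_f)$. For every real vector $b$,
\[
\Var\sum_fb_f\sigma_f\geq\frac{s^2}{k}\,\min_\phi\Bigl(\mu x\phi^2+\sum_fv_f(b_f-\phi)^2\Bigr).
\]

\emph{(c)} We have $\lambda_f\leq xy_f$ and $k/(\mu+\sum_gy_g)\leq x\leq x_f\leq\min\{k/\mu,\ (k+1)x/s^2\}$.
\end{lemma}

\begin{proof}
Let $\pi_{ab}=\Pr(\sigma_f=a,\sigma_g=b)$. Newton's inequalities give $\pi_{11}\pi_{00}\leq(1-1/k)\pi_{10}\pi_{01}$. So the covariance $\pi_{11}\pi_{00}-\pi_{10}\pi_{01}$ is nonpositive, which gives $\pi_{10}\pi_{01}\geq v_fv_g$ and then $\Cov(\sigma_f,\sigma_g)\leq-v_fv_g/k$. Since $\sigma_f=k-\sum_{g\neq f}\sigma_g$ we have $v_f\leq s^2-v_f$. Conditioning on $\sigma_f=1$ gives a law of the same kind, so the rest of (a) follows by induction.

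The first bound in (b) is the concavity of $\log\mathrm{e}_k$ on the positive orthant~\cite{ML}. The other two follow from $\Var\sum b_f\sigma_f=\frac12\sum_{f\neq g}|\Cov(\sigma_f,\sigma_g)|(b_f-b_g)^2$.

For (c), $\lambda_f=y_fc^f_{k-1}/c_k\leq xy_f$, and summing over $f$ gives the lower bound on $x$. Log-concavity of $(c^f_j)_j$ gives $x\leq x_f\leq c_k/c_{k+1}$. Moreover $(k+1)c_{k+1}/c_k=\sum_fy_f(1-\lambda_f)\geq s^2/x$. For general $\mu$ we have $kc^f_k\geq\mu c^f_{k-1}$, which gives the remaining bound.
\end{proof}

Write $\bar\sigma_f=\sigma_f-\lambda_f$. A vector $z$ is \emph{admissible} if $-1/(1-\lambda_f)\leq z_f\leq1/\lambda_f$ for all $f$; in that case $v_f|z_f|\leq1$. Define
\begin{equation}\label{W}
W(z)=\log\Ex\prod_f(1+z_f\bar\sigma_f).
\end{equation}
For a set $A$, the operator $\partial_A$ differentiates once in each variable indexed by $A$.

\begin{lemma}\label{large}
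Suppose that $s$ exceeds a suitable absolute constant. If $z$ is admissible, $\sum_fv_f|z_f|\leq s$ and $2\leq|A|\leq4$ then $\partial_AW(z)=O(s^{2-2|A|}\prod_{f\in A}v_f)$. Moreover, $\Cov(\sigma_f,\sigma_g)=-v_fv_gs^{-2}(1+O(1/s))$ for $f\neq g$.
\end{lemma}

\begin{proof}
We use the local Edgeworth expansion (see~\cite{DPR}). Let $T$ be a sum of independent Bernoulli variables with large variance $\varsigma^2$. Uniformly over integers $j=\Ex T+\omega\varsigma$ with $\omega=O(1)$,
\begin{equation}\label{edgeworth}
\log\Pr(T=j)=-\log(\sqrt{2\pi}\varsigma)-\omega^2/2+\sum_{l=1}^5\varsigma^{-l}P_l(\omega)+O(\varsigma^{-6}).
\end{equation}
Here the polynomials $P_l$ have bounded degrees and coefficients, they do not depend on $j$, and $\deg P_1\leq3$. (The expansion is uniform in the Bernoulli parameters, since each cumulant of order at least 2 is $O(\varsigma^2)$ and the characteristic function is bounded by $\exp(-c\varsigma^2\theta^2)$ for $|\theta|\leq\pi$.)

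The vector $\sigma$ consists of independent Bernoulli variables with means $q_f$, conditioned on their sum $T$ being $k$. By scaling $y$ we may assume that $\Ex T=k$. Then $k$ is a mode of $T$~\cite{Dar}, so $\Pr(T=k)\geq c/(1+\varsigma)$ by Chebyshev's inequality. Hence
\[
s^2\leq\sum_f\min(q_f,1-q_f)/\Pr(T=k)=O(\varsigma^2+\varsigma^3),
\]
and $\varsigma$ is large. Now \eqref{edgeworth} gives $q_f=\lambda_f+O(v_f/\varsigma)$, so $\varsigma^2=s^2+O(s)$.

Up to a sum of functions of one variable, $W(z)$ equals $\log\Pr(T=k)$ computed with the means
\[
q_f'=q_f+\frac{q_f(1-q_f)z_f}{1+z_f(q_f-\lambda_f)}.
\]
Here $dq'_f/dz_f=v_f(1+O(1/s))$, so the mean and variance of $T$ change by $O(s)$. Let $\psi(j)$ be the logarithm of the probability that the variables outside $A$ sum to $k-j$. Then $\Pr(T=k)$ is $e^{\psi(0)}$ times the expectation of
\[
\exp\Bigl(\sum_{\emptyset\neq B\subseteq A}\beta_B\prod_{f\in B}\sigma_f\Bigr)
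\]
over the independent variables in $A$, where $\beta_B$ is the $|B|$th difference of $\psi$ at 0. By \eqref{edgeworth}, $\beta_B$ is $O(1/s)$ if $|B|=1$, is $-s^{-2}(1+O(1/s))$ if $|B|=2$, and is $O(s^{2-2|B|})$ if $|B|\in\{3,4\}$.

Differentiate the logarithm of this expectation once in each $q_f'$ with $f\in A$. The result is analytic in $\beta$ near 0, uniformly in $q'$. It vanishes unless the sets $B$ with $\beta_B\neq0$ connect $A$. So every monomial $\prod\beta_B$ in its Taylor series has $\sum(|B|-1)\geq|A|-1$, which proves the first claim. If $|A|=2$ then the leading term is $\beta_A$, which proves the second.
\end{proof}

The proof of Theorem~\ref{main} has three parts. In Section~\ref{s:bethe} we show that $F$ satisfies almost the same recurrence as $Z$. This proves that $Z\sim F$ when there are very many monomers. In Section~\ref{s:decimation} we extend this to a number of monomers which is a small power of $M$, by revealing edges until few remain. In Section~\ref{s:switchings} a switching removes the last monomers. The corollaries are proved in Section~\ref{s:cor}.

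\section{The Bethe equations}\label{s:bethe}

In this section $S$ is any system, $M$ is its total degree and $p_e=M^{1-r}\prod_{i\in e}k_i$. Let $\Lambda\geq2$. A solution is \emph{$\Lambda$-tame}, with \emph{scale} $\xi>0$, if
\begin{itemize}
\item[(T1)] all the ratios $x_i/(\xi k_i)$ and $x_{ie}/(\xi k_i)$ lie in $[1/\Lambda,\Lambda]$, and $w_e\xi^rM^{r-1}\leq\Lambda$ for all $e$;
\item[(T2)] $\sum_ev_e\bigl(\sum_{i\in e}\phi_i\bigr)^2+\sum_i\mu x_i\phi_i^2\geq\Lambda^{-1}\sum_ik_i\phi_i^2$ for every real vector $\phi$.
\end{itemize}
The letter $C$ denotes constants depending only on $r$. We write $a\lesssim b$ or $a=\tO(b)$ if $|a|\leq\Lambda^Cb$; for vectors and matrices this is meant entrywise. We always assume that $M\geq\Lambda^C$ for a sufficiently large $C$.

For a $\Lambda$-tame solution we have $k_i\lesssim s_i^2\leq k_i$ and $\mu+\sum_{e\ni i}y_{ie}\lesssim1/\xi$. Also, for every edge $e$ and every set $A$ of vertices,
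\begin{equation}\label{codeg}
\frac{\lambda_e}{1-\lambda_e}\lesssim p_e,\qquad\sum_{f\supseteq A}\lambda_f\lesssim M\prod_{i\in A}\frac{k_i}M.
\end{equation}

\begin{lemma}\label{deriv}
Consider a $\Lambda$-tame solution. Let $z$ be admissible at vertex $i$, with $\sum_{f\neq e}v_f|z_f|\lesssim k_i/M$ for some $e$. Then $\partial_AW_i(z)\lesssim k_i^{1-|A|}\prod_{f\in A}v_f$ for $2\leq|A|\leq4$. Furthermore, for every flag,
\begin{equation}\label{sandwich}
x_{ie}=x_i\bigl(1+\tO(\lambda_e/k_i)\bigr),\qquad\frac{w_ex^e}{1+w_ex^e}\leq\lambda_e\leq2w_ex^e.
\end{equation}
\end{lemma}

\begin{proof}
Since $\sum_fv_f|z_f|\lesssim1$, Lemma~\ref{large} applies unless $k_i\lesssim1$. In that case $\lambda_f\lesssim v_f$, because $p_f\leq k_i$. Lemma~\ref{vertex}(a) gives $|\Ex\prod_{f\in B}\bar\sigma_f|\leq\prod_{f\in B}2\lambda_f$. Expanding the product in \eqref{W} shows that $\exp W_i=1+\tO(1/M)$, and that $\partial_B\exp W_i\lesssim\prod_{f\in B}v_f$ for $|B|\leq4$. The first claim follows.

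For a ghost $g$, the ratio $x_{ie}/x_i$ is the limit of $\Pr(\sigma_g=1\mid\sigma_e=0)/\lambda_g$. So the first part of \eqref{sandwich} is the case $z=0$, $A=\{e,g\}$. The lower bound on $\lambda_e$ holds as $x_{ie}\geq x_i$. If $i$ has least degree in $e$ then $\lambda_e\leq x_iy_{ie}$, and $(\lambda_e/k_j)^2\leq\lambda_e/(k_ik_j)\lesssim1/M$ for $j\in e\setminus i$. This gives the upper bound.
\end{proof}

Define matrices indexed by flags as follows, with all other entries zero:
\[
P_{(i,e),(i,f)}=\frac{\Cov(\sigma_{ie},\sigma_{if})}{v_e},\quad\bar P_{(i,e),(i,f)}=\frac{v_f}{k_i}\quad(e\neq f),\qquad Q_{(i,e),(j,e)}=1\quad(i\neq j).
\]
The value of $\cD$ does not depend on the coordinates used, and in logarithmic coordinates the Jacobian is $K=PQ$. Put $\bar K=\bar PQ$, and let $E$ be the matrix in which every entry of column $(j,f)$ is $v_f/M$. By Lemma~\ref{deriv} and \eqref{codeg}, we have $P\lesssim\bar P$ and
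\begin{equation}\label{kernel}
\tr\bar K=0,\qquad\bar K\one\lesssim\one,\qquad\bar K^2\lesssim E,\qquad E\bar P\lesssim E.
\end{equation}

\begin{lemma}\label{inverse}
At a $\Lambda$-tame solution, $G=(I-K)^{-1}$ exists and $G\lesssim I+\bar K+E$.
\end{lemma}

\begin{proof}
We use inner products in which an edge $e$, or a flag $(i,e)$, has weight $v_e$. Suppose that $(I-K)a=g$. Put $b=Qa$, $z_e=\sum_{i\in e}a_{ie}$ and $T_i=\sum_{e\ni i}b_{ie}\sigma_{ie}$. Then $\Cov(\sigma_{ie},T_i)=v_e(z_e-g_{ie})$ and $\sum_{i\in e}b_{ie}=(r-1)z_e$, so
\begin{equation}\label{energy}
\sum_i\Var T_i=(r-1)\|z\|^2-\langle b,g\rangle.
\end{equation}
If the covariance matrix at $i$ is at most $\diag(d_e)$ then $\Var T_i\geq\sum_e\Cov(\sigma_{ie},T_i)^2/d_e$. Hence
\[
\Var T_i\geq\sum_{e\ni i}(1-\eta_{ie})v_e(z_e-g_{ie})^2,
\]
where we may take $\eta_{ie}=\tO(M^{-1/6})$ if $k_i>M^{1/3}$, by Lemma~\ref{large}. If $k_i\leq M^{1/3}$ we take $\eta_{ie}=1/(2r)+(1-1/r)\lambda_e$, using a convex combination of the two bounds in Lemma~\ref{vertex}(b). An edge with two vertices of the second kind has $\lambda_e\lesssim M^{-1/3}$. So $\sum_{i\in e}\eta_{ie}\leq1-1/(3r)$ for every edge. Comparing with \eqref{energy} gives
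\[
\|z\|^2+\sum_i\Var T_i=O(\|b\|\|g\|+\|g\|^2).
\]
Let $\phi_i$ attain the minimum in Lemma~\ref{vertex}(b). Since $\sum_{i\in e}\phi_i=(r-1)z_e-\sum_{i\in e}(b_{ie}-\phi_i)$, property (T2) shows that $\|b\|^2\lesssim\|z\|^2+\sum_i\Var T_i$. Therefore $\|b\|\lesssim\|g\|$ and $\|a\|\lesssim\|g\|$. So $G$ exists and has operator norm $\tO(1)$. Finally, $G=I+K+K^2+K^3+K^2GK^2$, and $K^2GK^2\lesssim E$ by \eqref{kernel} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{unique}
\emph{(a)} If $\mu>0$ and $w_eM^{r-1}\leq(\Lambda-1)\mu^r$ for all $e$ then $S$ has exactly one solution, and it is $\Lambda$-tame.

\emph{(b)} If $\mu$ is increased by $h\leq\Lambda^{-C}/\xi$ then a $\Lambda$-tame solution with scale $\xi$ deforms smoothly through $2\Lambda$-tame solutions, and $\log F$ increases by $hX+\tO(h\xi+h^2\xi^2M)$.

\emph{(c)} Any system has at most one $\Lambda$-tame solution, and such a solution has $\cD>0$.
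\end{lemma}

\begin{proof}
(a) By Lemma~\ref{vertex}(c), every solution has $x_{ie}\leq k_i/\mu$, hence $\sum_ey_{ie}\leq(\Lambda-1)\mu$, and hence $\mu x_i\geq k_i/\Lambda$. So it is $\Lambda$-tame with scale $1/\mu$. Now shrink all weights to 0. The solutions stay in a compact set, and are nondegenerate by Lemma~\ref{inverse}. So their number and the sign of $\cD$ do not change. At the end there is one solution, with $\cD=1$.

(b) An infinitesimal increase in $\mu$ is the same as adding a ghost at each vertex. By Lemma~\ref{deriv}, with $y$ held fixed this changes $\log x_{ie}$ and $\log x_i$ at rate $\tO(x_i/k_i)=\tO(\xi)$. By Lemma~\ref{inverse}, the total derivatives are also $\tO(\xi)$. This gives the deformation and its tameness. The case $|A|=3$ of Lemma~\ref{deriv} shows that $dK/d\mu\lesssim\xi\bar K$, so $d\log\cD/d\mu\lesssim\xi$ by \eqref{kernel}. Now integrate the last identity in \eqref{envelope}.

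(c) Given two such solutions, let $\xi$ be the larger of their scales, and increase $\mu$ by $\Lambda^{-C}/\xi$. Then (a) applies, with a power of $\Lambda$ in place of $\Lambda$. Distinct nondegenerate branches cannot merge, and $\cD$ cannot change sign along them.
\end{proof}

From now on $F(S)$ refers to the tame solution. The exact recurrence for $Z$ is $Z(S/e)=\partial Z/\partial w_e$. The next lemma is its counterpart for $F$.

\begin{lemma}\label{step}
Let $S$ have a $\Lambda$-tame solution, and let $e$ be an edge. Put $\rho_{if}=1/k_i$ if $i\in e$ and $f\neq e$, and $\rho_{if}=1/M$ for all other flags. Then $S/e$ has a $\Lambda^C$-tame solution with the same scale. Its parameters satisfy $X'=X(1+\tO(1/M))$ and $\lambda_f'-\lambda_f\lesssim v_f\sum_{i\in f}\rho_{if}$ for $f\neq e$, where $\lambda'_f=0$ if $f$ is discarded. Moreover,
\[
\frac{w_eF(S/e)}{F(S)}=\frac{\partial\log F}{\partial\log w_e}+\tO(\lambda_e/M^2)=\lambda_e\bigl(1+\tO(1/M)\bigr).
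\]
If $\lambda_e\leq\Lambda^{-C}k_i$ for all $i\in e$ then $S-e$ also has such a solution, and $F(S-e)/F(S)=(1-\lambda_e)(1+\tO(1/M))$.
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} Let $\omega_f(z)=(1+z(1-\lambda_f))/(1-z\lambda_f)$. Starting from the given solution, multiply $w_e$ by $\omega_e(\tau)$, each $x_{if}$ by $\omega_f(a_{if})$, and each $y_{if}$ by $\omega_f(b_{if})$. We let $\tau$ run from 0 to the \emph{endpoint}, which is $1/\lambda_e$ for $S/e$ and $-1/(1-\lambda_e)$ for $S-e$. So $|\tau|v_e\leq1$. A dot denotes the derivative with respect to $\tau$ at 0, along the family of solutions.

Call the vertices and the edges \emph{nodes}, so that each flag joins two nodes. A node has an \emph{input} $z_p$ and an \emph{output} $o_p$ for each of its flags $p$. At a vertex the inputs are the $b_p$ and the outputs are the $a_p$; at an edge it is the other way round. At an edge $f$, let all the $\sigma_p$ equal a single Bernoulli variable $\sigma_f$ with mean $\lambda_f$, and define $W_f$ by \eqref{W}. Write $v_p=v_f$ if $p=(i,f)$. The Bethe equations now say that, at each node $\alpha\neq e$,
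\[
o_h=v_h^{-1}\,\partial_hW_\alpha(z)\big|_{z_h=0}.
\]
At $e$ they say that $v_eb_{ie}$ is the mean of $\bar\sigma_e$ after tilting by $(1+\tau\bar\sigma_e)\prod_{j\in e\setminus i}(1+a_{je}\bar\sigma_e)$.

Let $L=L^\alpha$ be the block of $P$ or $Q$ at $\alpha$; it has zero diagonal. If $z_p$ is the only nonzero input at $\alpha\neq e$ then, exactly,
\begin{equation}\label{single}
o_h=L_{hp}z_p,\qquad\partial_qo_h=L_{hq}+\kappa_{hqp}z_p-v_qL_{hp}L_{qp}z_p^2\quad(q\neq h),
\end{equation}
where $\kappa_{hqp}=\Ex(\bar\sigma_h\bar\sigma_q\bar\sigma_p)/v_h$ if $p\notin\{h,q\}$, and $\kappa_{hqp}=0$ otherwise.

\medskip\noindent\emph{Step 2: bounds near the given solution.} Suppose that $a$ is admissible and $a\lesssim\rho$, and compute $b$ from $a$. For $f\neq e$, \eqref{codeg} gives $\exp W_f=1+\tO(1/M)$, and all derivatives of $\exp W_f$ are $\tO(v_f)$. So $b_{jf}\lesssim\sum_{l\in f\setminus j}\rho_{lf}$. At $e$ we have $b_{ie}=\tau+\tO(1/(v_eM))\lesssim1/v_e$, with partial derivatives $O(1/v_e)$. Write $\rho^\alpha_p$ for the bound just given for the input $z_p$ at $\alpha$.

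Let $m_\alpha=k_j$ if $\alpha$ is the vertex $j$, let $m_\alpha=v_f$ if $\alpha$ is the edge $f$, and put $\nu_p=v_p/m_\alpha$ at $\alpha$. By \eqref{codeg}, at every vertex $j$,
\begin{equation}\label{inputs}
\sum_{p\neq(j,e)}\nu_p\rho^j_p\lesssim1/M.
\end{equation}
So Lemma~\ref{deriv} applies. Thus at each node $\alpha\neq e$, throughout the box between 0 and $z$,
\begin{equation}\label{nodes}
\partial_Ao_h\lesssim\prod_{p\in A}\nu_p\qquad(1\leq|A|\leq3).
\end{equation}
Let $P+\delta P$ and $Q+\delta Q$ be the Jacobians of the vertex maps and the edge maps at the present point. For $f\neq e$, \eqref{single}--\eqref{nodes} give
\[
\delta P_{(j,g),(j,f)}\lesssim\rho_{jg}\,v_f/k_j,\qquad\delta Q_{(j,f),(l,f)}\lesssim\sum_{i\in f\setminus\{j,l\}}\rho_{if}.
\]
For $f=e$ the corresponding bounds are $v_e/(k_jM)$ and $1/v_e$.

To multiply these bounds, put $k_i^*=M$ for $i\in e$ and $k_i^*=k_i$ otherwise. Put $v_e^*=M$, and $v_f^*=v_f\prod_{i\in e\cap f}(M/k_i)$ for $f\neq e$. Then $v^*_f\lesssim M\prod_{i\in f}(k_i^*/M)$, so the matrices $\bar P^*$, $\bar K^*$, $E^*$ formed from these numbers also satisfy \eqref{kernel}. Write $\widehat A=\diag(\rho)^{-1}A\diag(\rho)$. Comparing entries shows that
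\begin{equation}\label{hat}
\widehat G\lesssim I+\bar K^*+E^*,\qquad\widehat{\delta P\,Q},\ \widehat{P\,\delta Q}\lesssim\bar K^*/M,\qquad\widehat{\delta P\,\delta Q}\lesssim\bar K^*/M^2.
\end{equation}
Let $\delta K=\delta P\,Q+P\,\delta Q+\delta P\,\delta Q$. By \eqref{hat}, $\widehat G\,\widehat{\delta K}$ has absolute row sums $\tO(1/M)$. Hence $I-K-\delta K$ is invertible.

\medskip\noindent\emph{Step 3: following the solution.} Let $\one_e$ be the indicator vector of the flags of $e$. By \eqref{single}, the composite of the edge maps and the vertex maps sends 0 to $\tau P\one_e$. Also $\dot a=GP\one_e\lesssim v_e\rho$. By \eqref{hat}, a solution with $a\lesssim\rho$ satisfies $a=\tau P\one_e+Ka+\tO(\rho/M)$. Since $\bar K\rho\lesssim1/M$, it follows that
\begin{equation}\label{linear}
a=\tau\dot a+\tO(\rho/M),\qquad a=\tau P\one_e+\tO(1/M).
\end{equation}
By the first estimate, the solution cannot leave a fixed box $|a|\leq\Lambda^C\rho$ as $\tau$ varies. By the second, all $a_{if}\leq1/2$: for $\tau>0$ because $P\leq0$, and for $\tau<0$ by the extra hypothesis. So no $x_{if}$ grows by a factor of more than 3, and Lemma~\ref{vertex}(c) gives positive lower bounds before the endpoint. The implicit function theorem therefore continues the solution up to the endpoint, where we take a subsequential limit.

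On the surviving flags the limit is a solution of $S/e$ or $S-e$. The estimate for $\lambda_f'$ follows from $a\lesssim\rho$. The estimate for $X'$ follows from \eqref{nodes} applied to ghosts. Property (T1) follows from the upper bounds just given and Lemma~\ref{vertex}(c), and hence $v_f\lesssim v_f'$ on surviving edges. For (T2), extend $\phi$ by zero to any discarded vertices. By \eqref{codeg}, their edges contribute $\tO(M^{-1})\sum k_j\phi_j^2$ to the left side of (T2) for $S$. Let $\cE$ be that left side without the term of $e$. As $v_e\leq s_i^2/2$, for $i\in e$ we have
\[
v_e\phi_i^2\lesssim k_i^{-1}(s_i^2-v_e)\phi_i^2\lesssim\cE+M^{-1}\sum_jk_j\phi_j^2.
\]
So (T2) survives the removal of all these terms.

At the endpoint the Jacobian at node $e$ is zero. So $K+\delta K$ has zero columns at the flags of $e$. Once those flags are deleted, it has zero rows at discarded vertices. Once those are deleted too, it has zero columns at discarded edges. Hence the new determinant is $\cD'=\det(I-K-\delta K)$.

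\medskip\noindent\emph{Step 4: the change in $\cB$.} Let $\cB_\tau$ be $1-\tau\lambda_e$ times the value of $\cB$ at parameter $\tau$. From the definition of $\cB$, its limit at the endpoint is $w_e\cB(S/e)/\lambda_e$ or $\cB(S-e)/(1-\lambda_e)$. Let $v_e\chi$ be the mean of $\bar\sigma_e$ after tilting by $\prod_{i\in e}(1+a_{ie}\bar\sigma_e)$. By \eqref{envelope}, $d\log\cB_\tau/d\tau=v_e\chi/(1+\tau v_e\chi)$. Put $g_e=\sum_{i\in e}\dot a_{ie}$, so that $g_e\lesssim v_e/M$. By \eqref{linear}, $\chi=\tau g_e+\tO(M^{-2})$. Therefore
\begin{equation}\label{Bchange}
\log(\cB_\tau/\cB_0)=\tfrac12\tau^2v_eg_e+\tO(M^{-2}).
\end{equation}

\noindent\emph{Step 5: the change in $\cD$.} Now let $\tau$ be the endpoint. By \eqref{hat} and \eqref{kernel}, $|\tr(G\,\delta K)^d|\leq(\Lambda^C/M)^d$ for all $d\geq1$, and $\tr(G\,\delta P\,\delta Q)\lesssim M^{-2}$. So $\log(\cD'/\cD)\lesssim1/M$, and more precisely
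\begin{equation}\label{trace}
\log(\cD'/\cD)=-\sum_\alpha\sum_{h\neq q}R^\alpha_{qh}\,\delta L^\alpha_{hq}+\tO(M^{-2}).
\end{equation}
Here $\delta L^\alpha$ and $R^\alpha$ are the blocks at $\alpha$ of $\delta P$ and $QG$ if $\alpha$ is a vertex, and of $\delta Q$ and $GP$ if $\alpha$ is an edge. Lemma~\ref{inverse} and \eqref{codeg} give
\begin{equation}\label{loops}
\sum_h|R^\alpha_{qh}|\lesssim m_\alpha/M,\qquad R^\alpha_{qq}\lesssim v_q/M.
\end{equation}

A smooth function of $z$ differs from its value at 0, plus the sum of its increments along the axes, by at most $\sum_{p\neq p'}|z_pz_{p'}|$ times the suprema of the corresponding mixed derivatives. Apply this to $\partial_qo_h$. Since $\partial_q^2W=-(\partial_qW)^2$, \eqref{nodes} gives $\partial_p\partial_q^2o_h\lesssim v_q\nu_q\nu_p$ for $p\neq q$. So by \eqref{single}, at each $\alpha\neq e$,
\begin{equation}\label{dL}
\delta L_{hq}=\tau\dot L_{hq}-\tau^2v_q\sum_pL_{hp}L_{qp}\dot z_p^2+\tO\Bigl(\nu_q\Xi_\alpha+\nu_q\rho^\alpha_q\sum_{p\neq q}\nu_p\rho^\alpha_p\Bigr),
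\end{equation}
where
\[
\Xi_\alpha=\sum_{p\neq p'}\nu_p\nu_{p'}\rho^\alpha_p\rho^\alpha_{p'}+\sum_p\nu_p|z_p-\tau\dot z_p|.
\]
At $e$ we have $\delta L_{hq}=-1=\tau(1-2\lambda_e)-\tau^2v_e$. So \eqref{dL} holds there with an extra term $-\tau^2v_e$, and with error $\tO(1/M)$.

We claim that $\sum_\alpha m_\alpha\Xi_\alpha\lesssim1/M$. For the first sum in $\Xi_\alpha$, use \eqref{inputs} at vertices and $\sum_fv_f\sum_{i\neq j}\rho_{if}\rho_{jf}\lesssim1/M$ at edges. For the second, use \eqref{linear} and $\sum_{(i,f)}v_f\rho_{if}\lesssim1$, together with the estimate for $b_{ie}$ in Step~2 and the estimate $b_{jf}=(Qa)_{jf}+\tO(\sum_{i\neq l}\rho_{if}\rho_{lf})$ for $f\neq e$. By the claim and \eqref{loops}, the errors in \eqref{dL} contribute $\tO(M^{-2})$ to \eqref{trace}.

The linear terms contribute $\tau\,\partial\log\cD/\partial\log w_e$. The quadratic terms telescope. Indeed, $GP=P+P(QG)P$ and $QG=Q+Q(GP)Q$. So if the flag $p$ joins $\alpha$ to $\beta$ then
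\[
\sum_{h\neq q}v_qR^\alpha_{qh}L^\alpha_{hp}L^\alpha_{qp}=v_pR^\beta_{pp}-\sum_hv_hR^\alpha_{hh}(L^\alpha_{hp})^2.
\]
The input at $\alpha$ along $p$ is the output at $\beta$ along $p$. Hence the quadratic terms contribute
\[
\tau^2v_e\sum_{h\neq q}R^e_{qh}+\tau^2\sum_\alpha\sum_hv_hR^\alpha_{hh}\Bigl(\dot o_h^2-\sum_pL_{hp}^2\dot z_p^2\Bigr).
\]
Now $\dot o_h=\sum_pL_{hp}\dot z_p$, with an extra term 1 when $\alpha=e$. The cross terms in $\dot o_h^2$ contribute $\tO(M^{-2})$, by the claim and \eqref{loops}. What remains is $\tau^2v_e\sum_{h,q}R^e_{qh}=\tau^2v_eg_e$. Thus
\[
\log(\cD'/\cD)=\tau\,\frac{\partial\log\cD}{\partial\log w_e}+\tau^2v_eg_e+\tO(M^{-2}),
\]
and in particular the first term on the right is $\tO(1/M)$. When we subtract half of this from \eqref{Bchange}, the terms in $g_e$ cancel. Exponentiating and using \eqref{envelope} gives the stated formulae for $F$.
\end{proof}

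\begin{lemma}\label{many}
Under the hypothesis of Lemma~\ref{unique}\emph{(a)}, we have $Z=F\,(1+\tO(1/M))$.
\end{lemma}

\begin{proof}
Add a vertex of degree $M$ which lies in no edge. This multiplies both $Z$ and $F$ by $\mu^M/M!$. Consider the systems $S'$ obtained by repeatedly applying the operation $S\mapsto S/e$, and multiplying all weights by $\theta\in(0,1]$. Each has total degree between $M$ and $2M$, so Lemma~\ref{unique}(a) applies to it with $2^r\Lambda$ in place of $\Lambda$. Also $\sum_e\lambda_e\lesssim\theta M$. By Lemma~\ref{step},
\[
\partial_\theta F(S')=\sum_ew_eF(S'/e)+\tO(F(S')/M),
\]
while $Z$ satisfies the same equation without error. At $\theta=0$ we have $Z=F$. Induction on the number of edges gives $|\log(Z/F)|\leq\theta\Lambda^C/M$ for every $S'$.
\end{proof}

\section{The decimation}\label{s:decimation}

From now on $\kvec$ satisfies (A) and (B), and $M$ is its sum. Constants may depend on $r$ and $\eps$. The symbols $\lesssim$ and $\tO$ hide fixed powers of $\log M$, and \emph{tame} means $\Lambda$-tame for such a power $\Lambda$. We fix a sufficiently small constant $\delta\in(0,1/2)$, as required for \eqref{ZF} below.

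Condition (B) is used only in the next lemma. The degree of a set of vertices is the sum of the degrees of its members.

\begin{lemma}\label{bins}
There are a constant $\gamma>0$ and $u$ disjoint sets of vertices, called \emph{bins}, such that $\gamma M^{1/r}\leq u\leq M^{1/2}/\gamma$, $t\leq(1-3\gamma)u$, and every bin has degree between $\gamma M/u$ and $M/(\gamma u)$. Moreover, either every bin is a single vertex, or $\binom u{r-1}\geq10\kmax$ and $\binom ur\geq10M$.
\end{lemma}

\begin{proof}
Let $t'=\max(t,M^{1/r})$, and let $\beta>0$ be a small constant. Call a vertex \emph{small} if its degree is at most $\beta M/t'$. If the small vertices have total degree at least $\eps M/2$, group them greedily into bins with degrees in $[\beta M/t',2\beta M/t']$. Then $\eps t'/(5\beta)\leq u\leq t'/\beta$, and the second alternative holds.

Otherwise, by (B), the vertices $j>t$ which are not small have total degree at least $\eps M/2$. Each has degree at most $\min(M/t,t^{r-1})\leq M/t'$. So at least $t+\eps t'/2$ vertices are not small. Take as bins those among them with degree at most $4M/(\eps t')$. Then $t+\eps t'/4\leq u\leq t'/\beta$.
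\end{proof}

Put $q_0=M^{1/(2r)}$. A \emph{state} is a triple $(A,A',\theta)$, where $0<\theta\leq1$ and $A,A'$ are disjoint families of $r$-sets with $d_i(A)\leq k_i$ and $|A'|\leq q_0$. It defines a system with \emph{residual degrees} $k_i'=k_i-d_i(A)$ and total degree $M'$. The edges are the $r$-sets outside $A\cup A'$, each with weight $\theta$, and vertices of residual degree 0 are discarded as before. We show the activity as a subscript on $Z$ and $F$. A \emph{pattern} is a state with $\theta=1$ and $|A|+|A'|\leq q_0$.

A state has \emph{level} $l\geq1$ if $2^{-l}\leq\theta\leq2^{1-l}$. At level $l$ we write
\[
m=m_l=2^{-l}M,\qquad\bar u=\min(u,m),\qquad\xi=M^{1/r}/m.
\]
We only use levels with $m\geq M^{1/(20r)}$. A bin is \emph{active} if its residual degree is at least $\gamma m/(8r^2u)$. Being a positive integer, that degree is then $\Omega(m/\bar u)$.

A \emph{tuple} is a set $T$ of $r-1$ bins. If $U$ is a vertex or a bin which is disjoint from these bins, let $UT$ be the family of $r$-sets with one vertex from $U$ and one from each bin of $T$. This family is \emph{free} if it is disjoint from $A\cup A'$. A \emph{chain} between vertices $i$ and $i'$ is a triple $(T,B,T')$, made of $2r-1$ distinct bins, such that $iT$, $BT$, $BT'$ and $i'T'$ are free.

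Let $\Lambda_0\geq\log M$ be a fixed power of $\log M$. A state is \emph{regular} at level $l$ if
\begin{itemize}
\item[(R1)] any two vertices are joined by at least $\bar u^{2r-1}/\Lambda_0$ chains of active bins;
\item[(R2)] when $m\geq u^{1+\delta/2}$, at most $\gamma u$ bins are inactive.
\end{itemize}
Every pattern is regular at level 1, even with $\Lambda_0=\log M$, since $q_0=o(u)$.

\begin{lemma}\label{improve}
Consider a regular state with $\mu\lesssim1/\xi$, and allow its edge weights to be anywhere in $[\theta,2\theta]$. Suppose that it has a tame solution with $X\lesssim M^{1/r}$. Then this solution is $\Lambda_1$-tame with scale $\xi$, and $m/\Lambda_1\leq M'\leq\Lambda_1m$. Here $\Lambda_1$ is a power of $\log M$ which depends on $\Lambda_0$ and on the bounds for $\mu$ and $X$, but not on the original tameness constant.
\end{lemma}

\begin{proof}
No implicit constant below depends on the original tameness constant. By (R1) there are $\gtrsim\bar u$ active bins, so $M'\gtrsim m$. By \eqref{envelope} and \eqref{sandwich},
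\[
k_i'\leq x_i(\mu+4\theta X^{r-1})\lesssim x_i/\xi.
\]
Hence $M'\lesssim m$, and there are $\lesssim\bar u$ active bins.

For each vertex $i$, the number of tuples $T$ of active bins with $iT$ free exceeds $k_i'$ by $\gtrsim\bar u^{r-1}$. If $m<u^{1+\delta/2}$ this follows from (R1), since $\bar u^{r-1}\geq m^{3/2}$. Otherwise at least $(1-2\gamma)u$ active bins avoid $i$ and the members of $A'$. They form at least $\kmax+\Omega(u^{r-1})$ tuples, and $A$ meets $iT$ for at most $k_i-k_i'$ of these.

Every active bin $B$ has $\sum_{j\in B}x_j\gtrsim\xi m/\bar u$. Since $z/(1+z)$ is subadditive, \eqref{sandwich} shows that each of the above tuples has $\sum_{e\in iT}\lambda_e\geq z/(1+z)$, for some $z\gtrsim x_i/(\xi\bar u^{r-1})$ independent of $T$. These sums total at most $k_i'$. Therefore
\begin{equation}\label{capacity}
x_i\lesssim\xi k_i'.
\end{equation}

Call an active bin \emph{moderate} if its residual degree is at most $(\log M)^Cm/\bar u$. Choose $C$ so large that at least half of the chains in (R1) use only moderate bins. Let $e$ be an edge in a free family $iT$, where the bins of $T$ are moderate. Computing $p_e$ with the residual degrees, we have $p_e\lesssim1$, and $p_e/k_j'\lesssim1/\bar u$ for all $j\in e$, since $r\geq3$. So $x_{je}\leq2x_j$ by \eqref{sandwich}, and hence
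\begin{equation}\label{moderate}
v_e\gtrsim p_e.
\end{equation}
Thus $s_i^2\gtrsim k_i'$, and Lemma~\ref{vertex}(c) completes the proof of (T1).

Let $\cE$ be the left side of (T2). Let $\phi_B$ be the mean of $\phi$ on the bin $B$, weighted by residual degree, and let $\phi_T=\sum_{B\in T}\phi_B$. By \eqref{moderate} and Jensen's inequality,
\begin{equation}\label{jensen}
\sum_{iT}\frac{k_i'}{\bar u^{r-1}}(\phi_i+\phi_T)^2+\sum_{BT}\frac m{\bar u^r}(\phi_B+\phi_T)^2\lesssim\cE,
\end{equation}
where the sums are over free families with moderate bins. For a chain we have
\[
\phi_i-\phi_{i'}=(\phi_i+\phi_T)-(\phi_B+\phi_T)+(\phi_B+\phi_{T'})-(\phi_{i'}+\phi_{T'}).
\]
Square this, average over chains, and sum with weights $k_i'k_{i'}'/m$. We obtain $\sum_ik_i'(\phi_i-\bar\phi)^2\lesssim\cE$, where $\bar\phi$ is the weighted mean of $\phi$. The first sum in \eqref{jensen} then gives $m\bar\phi^2\lesssim\cE$. This proves (T2).
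\end{proof}

Next we use condition (A).

\begin{lemma}\label{exist}
Give every $r$-subset of $[n]$ a weight in $[1,2]$, and let $0\leq\mu\leq M^{1-1/r}$. The resulting system with degrees $\kvec$ has a tame solution with scale $\xi_0=M^{1/r-1}$.
\end{lemma}

\begin{proof}
For $\mu=1/\xi_0$ we may use Lemma~\ref{unique}(a). Now decrease $\mu$, following the solution by Lemma~\ref{inverse} and the implicit function theorem. By Lemma~\ref{improve} this can be continued to $\mu=0$, provided that every tame solution has $X\lesssim M^{1/r}$ with a constant independent of its tameness. We now prove this.

Put $\beta_i=\log(x_i/(\xi_0k_i))$ and $\beta_e=\sum_{i\in e}\beta_i$, so that $x^e=p_e\exp(\beta_e)$. Split the vertices into $O(\log M)$ classes, such that within a class the $\beta_i$ have the same sign and the degrees differ by a factor of at most $1+\eps/4$. By (A), the vector with entries $(1\pm\eps)k_i$, using the sign of $\beta_i$, has a fractional realisation. Average it over all permutations which preserve the classes. This gives weights $\lambda^*_e\in[0,1]$, whose degrees $k_i^*$ satisfy $(k_i^*-k_i)\beta_i\geq\eps k_i|\beta_i|/2$.

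Let $M(i)$ be the degree of the class of $i$. The weight $\lambda_e^*$ depends only on the classes of the vertices of $e$, and the total weight is $O(M)$. So $\lambda^*_e/p_e=O(\prod_{i\in e}M/M(i))$. Writing $\log^+=\max(\log,0)$, Jensen's inequality gives
\[
\sum_e\lambda_e^*\log^+(\lambda^*_e/p_e)\leq O(M)+\sum_ik_i^*\log(M/M(i))=O(M\log\log M).
\]

We claim that
\[
(\lambda_e^*-\lambda_e)\beta_e\leq\lambda_e^*\log^+(\lambda_e^*/p_e)+2\lambda_e^*+4p_e.
\]
If $\beta_e\leq0$ this follows from $\lambda_e\leq4p_e\exp(\beta_e)$. Otherwise we may assume that $\omega=\beta_e-\log^+(\lambda_e^*/p_e)$ is positive, and it is enough to show that $(\lambda_e^*-\lambda_e)\omega\leq2\lambda_e^*$. By \eqref{sandwich}, $\lambda_e/(1-\lambda_e)\geq\lambda_e^*\exp(\omega)$. If $\lambda_e^*\leq1/2$ then $\lambda_e^*>\lambda_e$ forces $\omega<\log2$. If $\lambda_e^*>1/2$ then $(1-\lambda_e)\omega\leq2\omega\exp(-\omega)\leq1$. This proves the claim.

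Since $-\mu x_i\beta_i\leq k_i$, we deduce from \eqref{envelope} that
\[
\frac\eps2\sum_ik_i|\beta_i|\leq\sum_e(\lambda_e^*-\lambda_e)\beta_e-\sum_i\mu x_i\beta_i=O(M\log\log M).
\]
So on all but $\gamma u$ bins the weighted mean of $|\beta_j|$ is $O(\log\log M)$, and on these bins $\sum_{j\in B}x_j\gtrsim\xi_0M/u$. The proof of \eqref{capacity}, with these bins in place of the active ones, gives $x_i\lesssim\xi_0k_i$ for all $i$. Hence $X\lesssim M^{1/r}$.
\end{proof}

With unit weights and $\mu=0$ this is the solution in Theorem~\ref{main}. Write $X_\circ$ and $F_\circ$ for its values of $X$ and $F$. Any solution in the range stated in the theorem satisfies (T1), by Lemma~\ref{vertex}(c). It therefore satisfies \eqref{moderate}, and so (T2). Uniqueness and $\cD>0$ now follow from Lemma~\ref{unique}(c).

Put $N_l=m_l^{1-\delta}$ and $\mu_l=N_l/X_\circ$. Consider a state of level $l$ with $m_l\lesssim M'\lesssim m_l$. It has $\theta(M')^{r-1}\lesssim m_l^{r\delta}\mu_l^r$. So if $\delta$ is small enough then Lemma~\ref{many} gives
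\begin{equation}\label{ZF}
Z_{\mu_l}=F_{\mu_l}\bigl(1+O(m_l^{-1/2})\bigr),
\end{equation}
and this remains true for weights in $[\theta,2\theta]$. Suppose that the state also has a tame solution with scale $\xi$ at $\mu=0$, and let $X$ refer to that solution. For any level $l'\geq l$, Lemma~\ref{unique}(b) gives
\begin{equation}\label{Fmu}
\log F_\mu=\log F_0+\mu X+o(N_{l'})\qquad(0\leq\mu\leq4\mu_{l'}).
\end{equation}

Let $H$ be a hypergraph with $d_i(H)\leq k_i$ for all $i$. Call $H$ \emph{open} if any two vertices are joined by at least $u^{2r-1}(\log M)/\Lambda_0$ chains in the state $(H,\emptyset,1)$.

\begin{lemma}\label{open}
We can choose $\Lambda_0$ so that, with unit edge weights and $\mu=\mu_1$, the hypergraphs which are not open have total weight at most $F_\circ\exp(-M^{1-\delta/2})$.
\end{lemma}

\begin{proof}
In the second case of Lemma~\ref{bins} every $H$ is open, because a random triple $(T,B,T')$ fails each of the four conditions with probability at most $1/10+o(1)$. So assume that the bins are single vertices.

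By Lemmas~\ref{exist} and~\ref{step} there is $\zeta\gtrsim1$ such that $\partial\log F_{\mu_1}/\partial\log w_e\leq1-\zeta$, for all weights in $[1,2]$ and all $r$-sets $e$ of bins. Let $\cF$ be a family of $\Omega(u^r)$ such sets. Doubling the weights on $\cF$ multiplies $F_{\mu_1}$ by at most $2^{(1-\zeta)|\cF|}$. By \eqref{ZF} and \eqref{Fmu}, the hypergraphs with $|\cF\setminus H|\leq\zeta|\cF|/2$ therefore have total weight at most
\[
2^{-\zeta|\cF|/2}\exp(2N_1)\,F_\circ.
\]
Apply this to each family of size $\Omega(u^r)$ formed by joining every bin in some set $\mathcal U$ to every tuple, not containing it, in some set $\mathcal T$. There are at most $2^{u+u^{r-1}}$ such families, and $u^r=\Omega(M)$. So the exceptional hypergraphs have total weight within the stated bound.

Let $H$ be any other hypergraph, and let $i$ be a vertex. The set $\mathcal T$ of tuples with $iT$ free has size at least $\binom{u-1}{r-1}-\kmax=\Omega(u^{r-1})$. For a small constant $c$, let $\mathcal U$ be the set of bins $B$ such that $BT$ is free for fewer than $c\zeta u^{r-1}$ tuples $T\in\mathcal T$. Then $|\mathcal U|<u/3$, as $H$ is not exceptional. The same holds for a second vertex $i'$. So at least $u/3$ bins are outside both sets, giving $\Omega(\zeta^2u^{2r-1})$ chains.
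\end{proof}

We fix this value of $\Lambda_0$, and come to the main lemma of this section.

\begin{lemma}\label{few}
Let $S$ be a pattern which has a tame solution at $\mu=0$, with $X\leq2X_\circ$ and $F_0(S)\geq\exp(-\sqrt M)F_\circ$. Then for every level $L$,
\[
Z_{\mu_L}(S)=F_{\mu_L}(S)\bigl(1+O(m_L^{-1/2})\bigr).
\]
\end{lemma}

\begin{proof}
In a \emph{history} we start from $S$, let $\theta$ decrease from 1, and add edges $e_1,e_2,\ldots$ of the current system to $A$ at times $\theta_1>\theta_2>\cdots$. The history \emph{fails}, and stops, as soon as the state is not regular at the current level or its solution at $\mu=0$ has $X\geq4X_\circ$. Otherwise it stops at $\theta=2^{-L}$.

Between additions, the solution at $\mu=0$ is simply rescaled. After an addition we apply Lemma~\ref{step}, followed by Lemma~\ref{improve} unless the history has failed. So all states in a history, including the last, have uniformly tame solutions, and \eqref{ZF} and \eqref{Fmu} apply to them.

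Let $\int$ denote summation over the edges and integration over the times of a stopped history, with the integrand evaluated at its last state. We have $\partial_\theta Z_\mu(S')=\sum_eZ_\mu(S'/e)$ for every state $S'$. For $\mu\leq4\mu_L$, Lemmas~\ref{unique} and~\ref{step} show that $F_\mu$ satisfies the same equation before the history stops, with error $\tO(F_\mu/(\theta^2M))$. Integrating and iterating these equations gives
\begin{equation}\label{paths}
Z_\mu(S)=\int Z_\mu,\qquad F_\mu(S)=\bigl(1+\tO(1/m_L)\bigr)\int F_\mu.
\end{equation}
Let $I_l$ be the integral of $Z_{\mu_l}$ over the histories which fail at level $l$. We claim that
\begin{equation}\label{fail}
I_l\leq2\exp(-3N_l)F_0(S)+\exp(-m_l^{1-\delta/2})Z_{\mu_l}(S).
\end{equation}

First consider failures with $X\geq4X_\circ$. At such a state, $Z_{\mu_l}\leq\exp(-(12-o(1))N_l)F_{4\mu_l}$ by \eqref{ZF} and \eqref{Fmu}. By \eqref{paths} with $l$ in place of $L$, the integral of $F_{4\mu_l}$ over these histories is at most
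\[
2F_{4\mu_l}(S)\leq\exp((8+o(1))N_l)F_0(S).
\]
So they contribute at most $\exp(-3N_l)F_0(S)$.

Now consider failures of regularity. The measure on histories with density $Z_{\mu_l}$ arises as follows. Choose $H$ compatible with $S$ according to its weight, and add its remaining edges at independent uniform times in $[0,1]$. By Lemma~\ref{open}, the hypergraphs which are not open contribute at most $\exp(-3N_l)F_0(S)$. So fix an open $H$.

Ignore the $O(q_0)$ bins which meet the sets in the pattern. This loses a negligible proportion of the chains of $H$, and the remaining chains stay free throughout the history. A bin in which $H$ uses at most half of the degree is always active. Every other bin meets at least $\gamma M/(2ru)$ edges of $H$. By Hall's theorem these bins can be assigned disjoint sets of at least $\gamma M/(4r^2u)$ incident edges. By the Chernoff bound, the set of bins which are active throughout level $l$ contains a binomial random subset of density $1-\exp(-cm/u)$, for a constant $c>0$.

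If $m\geq u^{1+\delta/2}$ then this subset omits at most $u/\Lambda_0$ bins, except with probability at most $2^u\exp(-cm/\Lambda_0)$. That implies (R1) and (R2).

If $m<u^{1+\delta/2}$, we thin the subset to density $\Theta(\bar u/u)$ and use Janson's inequality~\cite{Jan}. This states that if $Y$ counts the members of a family of sets which lie inside a binomial random subset, then $\Pr(Y\leq\Ex Y/2)\leq\exp(-(\Ex Y)^2/(8\Delta))$. Here $\Delta$ is the expected number of ordered intersecting pairs of such members, equal pairs included. For the chains between two given vertices, $\Ex Y=\Omega(\bar u^{2r-1}(\log M)/\Lambda_0)$ and $\Delta=O(\bar u^{4r-3})$. So (R1) fails with probability at most $n^2\exp(-\bar u/\Lambda_0^2)$, where $\bar u\geq m^{1/(1+\delta/2)}$. In both cases the probability is at most $\exp(-m^{1-\delta/2})$, which proves \eqref{fail}.

We finish by induction on $L$. For $l<L$ the induction hypothesis and \eqref{Fmu} give $Z_{\mu_l}(S)\leq\exp(3N_l)F_0(S)$, so $I_l\leq3\exp(-3N_l)F_0(S)$. At a state which fails at level $l\leq L$, both $Z_{\mu_L}$ and $F_{\mu_L}$ are at most $\exp(N_l)Z_{\mu_l}$. So, for $\mu=\mu_L$, the failed histories contribute
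\[
O(\exp(-N_L))\,\bigl(Z_{\mu_L}(S)+F_{\mu_L}(S)\bigr)
\]
to each integral in \eqref{paths}. On the other histories we may compare the two integrands by \eqref{ZF}, and the lemma follows.
\end{proof}

\section{The switchings}\label{s:switchings}

Let $L$ be the last level, so that $M^{1/(20r)}\leq m_L<2M^{1/(20r)}$. Write $\mu=\mu_L$ and $N=N_L=\mu X_\circ$. Hypergraphs are weighted using unit edge weights and activity $\mu$, but $x_i$ and $\lambda_e$ refer to the solution in Theorem~\ref{main}.

The \emph{core} is the union of the bins. An $r$-set is \emph{central} if at least $r-1$ of its vertices are in the core. A central set $e$ has $p_e=O(1)$, and $p_e/k_i=O(1/u)$ for all $i\in e$. So by \eqref{sandwich},
\begin{equation}\label{central}
\lambda_e/(1-\lambda_e)=x^e\bigl(1+\tO(1/u)\bigr).
\end{equation}

A \emph{switching} is specified by a sequence $\ivec=(i_1,\ldots,i_r)\in[n]^r$, core vertices $j_1,\ldots,j_r$, and $(r-1)$-subsets $g_1,\ldots,g_r$ of the core. The sets $\{j_a\}$ and $g_a$ must be pairwise disjoint and must avoid $\ivec$, but $\ivec$ may have repeated entries. The switching removes the $r$ edges $g_a\cup\{j_a\}$, and inserts the $r$ edges $g_a\cup\{i_a\}$ and the edge $\{j_1,\ldots,j_r\}$. Its effect is to use up one monomer at each $i_a$.

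The switching is \emph{legal} for $H$ if $H$ contains the sets to be removed and none of the sets to be inserted. Its reverse is legal for $H$ if the opposite holds. We give the switching the \emph{value} $\prod_a1/\Gamma(i_a,j_a)$, where
\[
\Gamma(i,j)=\sum_g\frac{x^g}{(1+x_ix^g)(1+x_jx^g)}
\]
and the sum is over the $(r-1)$-subsets of the core. Note that $M^{1-1/r}\lesssim\Gamma(i,j)\lesssim M^{1-1/r}$.

Let $Y_\ivec(H)$ be the total value of the legal switchings with the given $\ivec$. Let $Y'(H)$ be the total value of all legal reverse switchings. Put $Y=r!\sum_e\lambda_e$, where the sum is over the $r$-subsets of the core, so that $M\lesssim Y\lesssim M$. If the edges of $H$ were chosen independently with probabilities $\lambda_e$ then \eqref{central} would give
\begin{equation}\label{means}
\Ex Y_\ivec=Y\bigl(1+\tO(1/u)\bigr),\qquad\Ex Y'=X_\circ^r\,Y\bigl(1+\tO(1/u)\bigr).
\end{equation}
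Indeed, the sum over $g_a$ gives $x_{j_a}\Gamma(i_a,j_a)$ in the first case and $x_{i_a}\Gamma(i_a,j_a)$ in the second. The disjointness conditions cost a relative error of $\tO(1/u)$.

\begin{lemma}\label{conc}
Let $\eta=M^{-1/(8r)}$ and $0\leq j\leq4N$. Apart from hypergraphs of total weight at most $F_\circ\exp(-M^{1/(5r)})$, every $H$ with $M/r-j$ edges satisfies
\[
Y_\ivec(H)=(1+O(\eta))Y\quad\text{for all }\ivec,\qquad Y'(H)=(1+O(\eta))X_\circ^rY.
\]
\end{lemma}

\begin{proof}
Let $\Theta(H)$ be one of the $n^r+1$ ratios $Y_\ivec(H)/Y$ and $Y'(H)/(X_\circ^rY)$. We estimate $\Theta(H)$ by making $\lfloor q_0/(2r+1)\rfloor$ \emph{probes}.

In a probe we pick $r$ edges of $H$ in turn (or $r+1$, for $Y'$). Each is chosen uniformly among the edges not yet seen, and is ordered at random. We read these as the edges to be removed by a switching, or by a reverse switching. If they satisfy the conditions on the vertices, we query whether each set to be inserted lies in $H$. The \emph{score} is a fixed multiple of the value of the switching if it is legal, and 0 otherwise. For a suitable multiple the scores are $\tO(1)$, and their conditional mean, given $H$ and the earlier probes, is $\Theta(H)+\tO(q_0/M)$. So if $|\Theta(H)-1|>3\eta$ then, with probability at least $1/2$, the average score differs from 1 by more than $2\eta$.

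At each moment the information obtained is a pattern. We compare with a \emph{simulated} run which has no underlying $H$. Let $\lambda'$ belong to the solution of the current pattern at activity 0. The simulation picks $e$ with probability proportional to $\lambda'_e$, and answers a new query about $e$ positively with probability $\lambda_e'$.

All queried sets are central. So Lemmas~\ref{step} and~\ref{improve} show, by induction, that every pattern reached has a uniformly tame solution with $X\leq2X_\circ$. They also show that $\sum_f|\lambda_f'-\lambda_f|\lesssim q_0$, and that $\lambda_f'-\lambda_f\lesssim q_0/u$ for central sets $f$ outside the pattern. A queried set contains a core vertex of an edge just picked, so it is already in the pattern with probability $\tO(q_0/u)$. By \eqref{means}, each simulated score has conditional mean $1+\tO(q_0/u)$. By Azuma's inequality, the simulated average differs from 1 by more than $2\eta$ with probability at most $\exp(-M^{1/(4r)}/(\log M)^C)$.

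Consider a complete transcript of the probes, with final pattern $S$. By Lemma~\ref{step}, $F_0(S)/F_\circ$ is asymptotic to the product of the factors $\lambda_e'$ or $1-\lambda_e'$ along the transcript. Each factor is at least $M^{-r}$, so Lemma~\ref{few} applies and gives $Z_\mu(S)\leq\exp(3N)F_0(S)$. When $d$ edges have been seen, a real pick has denominator $M/r-j-d$, and a simulated pick has denominator $\sum_e\lambda_e'=M/r-d$. So the probability of the transcript, summed over all $H$ with $M/r-j$ edges according to their weights, is at most $\exp(4N)F_\circ$ times its simulated probability. Sum this over the transcripts with a deviant average, and over the choices of $\Theta$.
\end{proof}

Let $S_j$ be the total weight of the hypergraphs with $M/r-j$ edges. Thus $S_0=|\Hrk|$.

\begin{lemma}\label{ratio}
Uniformly for $0\leq j\leq\lceil3N\rceil$,
\[
S_j=\frac{N^{rj}}{(rj)!}\Bigl((1+O(N\eta))\,S_0+O(F_\circ/M)\Bigr).
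\]
\end{lemma}

\begin{proof}
Let $\Omega_j$ be the set of hypergraphs $H$ with $M/r-j$ edges, each equipped with a list in which vertex $i$ occurs $k_i-d_i(H)$ times. Then $S_j=\mu^{rj}|\Omega_j|/(rj)!$. Put $R_j=|\Omega_j|/X_\circ^{rj}=S_j(rj)!/N^{rj}$.

Take an element of $\Omega_{j+1}$, and let $\ivec$ consist of the last $r$ entries of its list. Applying a legal switching with this $\ivec$, and deleting those entries, gives an element of $\Omega_j$ with a legal reverse switching. This is a bijection which preserves values, so
\[
\sum_{\Omega_{j+1}}Y_\ivec(H)=\sum_{\Omega_j}Y'(H).
\]
For every $H$ we have $Y_\ivec(H)\lesssim Y$ and $Y'(H)\lesssim X_\circ^rY$. So Lemma~\ref{conc} gives
\[
R_{j+1}=(1+O(\eta))R_j+\tO\bigl((rj+r)!\,\exp(-M^{1/(5r)})F_\circ\bigr).
\]
The last term is $O(F_\circ/M^2)$, and $N\eta=o(1)$. Iterating from $R_0=S_0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
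The claims about the solution were proved after Lemma~\ref{exist}. Lemma~\ref{few} for the empty pattern, together with Lemma~\ref{unique}(b), gives
\[
\sum_jS_j=F_\circ\exp(N)\bigl(1+O(M^{-1/(40r)})\bigr).
\]
At level $L-1$ the same lemmas give $Z_{\mu_{L-1}}\leq\exp(3N)F_\circ$. Since $\mu_{L-1}=2^{1-\delta}\mu$, the terms with $j>3N$ total at most $2^{-3r(1-\delta)N}\exp(3N)F_\circ\leq F_\circ$. Also
\[
\sum_{j\leq\lceil3N\rceil}\frac{N^{rj}}{(rj)!}=\frac{\exp(N)}r\bigl(1+O(\exp(-cN))\bigr)
\]
for some constant $c>0$. Lemma~\ref{ratio} now gives $S_0=rF_\circ(1+O(M^{-1/(40r)}))$, as required.
\end{proof}

\section{The corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{explicit}]
The fractionally realisable vectors form a convex set. In cases (a) and (b) condition (B) is clear, and we check (A) with $\eps/5$ in place of $\eps$. Let $\kvec'$ be a perturbed vector, sorted in decreasing order, with sum $M'$.

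(a) The sum $J'$ of its first $t$ entries is at most $M'/r$. Put $T=M'-J'$ and $s=\lfloor T/k_t'\rfloor$. Then $s\geq2t$, so $\binom{s-1}{r-1}\geq2\binom t{r-1}\geq k_1'$. The remaining entries lie in $[0,T/s]$ and sum to $T$. By convexity, we may replace them by the value $T/s$ on some $s$-set $U$, and 0 elsewhere. For each $i\leq t$, spread the degree $k_i'$ evenly over the $r$-sets consisting of $i$ and $r-1$ vertices of $U$. Each vertex of $U$ then needs further degree $(T-(r-1)J')/s\in[0,k_t']$, which we spread evenly over the $r$-subsets of $U$. All weights used are at most 1.

(b) Put $s=\lfloor M'/k_1'\rfloor$. The hypothesis implies that $M/\kmax\to\infty$, and so $s-1\geq(1+\eps/5)t$. Hence $\binom{s-1}{r-1}\geq k_1'$. The vector $\kvec'$ is a convex combination of vectors equal to $k_1'$ on at least $s$ vertices and 0 elsewhere. Each of these is realised by constant weights on the $r$-subsets of its support.

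(c) By (A) we have $(1+\eps)\kmax\leq\binom{n-1}{r-1}$. So $t\leq(1-c)n$ for a constant $c>0$, and $M-J\geq c\eps M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{constant}]
By Corollary~\ref{explicit}(a), it is enough to show that $\cD\to re^{1-r}$. Every flag has $\lambda_e/k_i\lesssim M^{-\eps}$, so $x_{ie}\sim x_i$. Vertices outside $[t]$ have degree at most $J/t$. So an $r$-set with at most one vertex in $[t]$ has $p_e\leq M^{-\eps}$. The other $r$-sets through $i$ have $\sum\lambda_e\lesssim k_iJ/M$. It follows that $s_i^2\sim k_i\sim x_iX^{r-1}/(r-1)!$, and that $v_e\sim(r-1)!\,p_e$ when $e$ avoids $[t]$.

Next, $\Cov(\sigma_{ie},\sigma_{if})\sim-v_ev_f/k_i$ uniformly for $e\neq f$. If $k_i\geq M^{\eps/5}$ this follows from Lemma~\ref{large}. Otherwise let $\Sigma=\sum_fy_{if}$, so that $y_{if}\lesssim M^{-\eps}\Sigma$. For $j\leq k_i$ we have $\mathrm{e}_j(y_{if}:f\ni i)=(1+\tO(k_i^2M^{-\eps}))\Sigma^j/j!$, even with two variables deleted. So
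\[
\Ex\sigma_{ie}\sigma_{if}=\lambda_e\lambda_f(1-1/k_i)\bigl(1+\tO(k_i^2M^{-\eps})\bigr),
\]
which is enough. Thus $K\sim-\bar K$ entrywise.

In $\tr\bar K^2$ and $\tr\bar K^3$, the terms which use a vertex of $[t]$, or have an unforced coincidence of vertices, contribute $\tO(J/M)$. For distinct $i,j\notin[t]$ we have $\sum_{e\ni i,j}v_e\sim(r-1)k_ik_j/M$. Hence $\tr K^d\to(1-r)^d$ for $d=2,3$, while $\tr K=0$. Similarly $(K^2)_{(i,e),(j,f)}\sim(r-1)^2v_f/M$ when $e$, $f$ and $[t]$ are pairwise disjoint. Together with \eqref{kernel}, this shows that the squared Hilbert--Schmidt norm of $K^2$, for the inner product with weights $v_e$, tends to $(r-1)^4$.

Now $K\one=(1-r)\one$. By Schur's inequality the other eigenvalues $z$ of $K$ satisfy $\sum|z|^4\to0$. By the trace estimates they satisfy $\sum z=r-1$, $\sum z^2\to0$ and $\sum z^3\to0$. Therefore $\log\cD=\log r+\sum\log(1-z)\to\log r-(r-1)$.
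\end{proof}

\end{document}
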